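\documentclass{amsart}
\usepackage{amssymb,amscd}
\usepackage{fullpage}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
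\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sg}{\mathrm{sg}}
\newcommand{\cdh}{\mathrm{cdh}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title{$K$-theoretic Poincar\'e duality for singular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The algebraic $K$-theory of a regular variety agrees with its $G$-theory. Over a perfect field, we prove the converse for quasi-affine varieties and for varieties with isolated singularities. We then show that the converse fails for normal projective varieties over every field. The singularity categories of our examples are phantoms, and the examples are $K_m$-regular for all $m$ even when the ground field is finite. Over $\CC$, we also give a counterexample which is not a local complete intersection.
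\end{abstract}
\maketitle

\section{Introduction}

A variety $X$ has two algebraic $K$-theories: the cohomology theory $K_*(X)$ built from perfect complexes, and the Borel--Moore homology theory $G_*(X)$ built from coherent sheaves. Cap product with the fundamental class $[\cO_X]$ gives the \emph{Cartan maps}
\[
c_n\colon K_n(X)\longrightarrow G_n(X).
\]
We say that $X$ \emph{satisfies Poincar\'e duality} if $c_n$ is bijective for every $n\in\ZZ$. By Quillen's resolution theorem \cite[\S4 and \S7]{Quillen}, every regular variety has this property. Our subject is the converse, which to our knowledge has not been settled.

\begin{question}\label{q:main}
Let $X$ be a normal variety which satisfies Poincar\'e duality. Must $X$ be regular?
\end{question}

Equivalently, one asks whether the singularity category $D_{\sg}(X)=D^b(X)/\Perf(X)$ must vanish when its $K$-theory does. The lowest degrees are not enough to decide this: for isolated quotient singularities, Pavic and Shinder \cite{PavicShinder} proved that $K_0(D_{\sg}(X))$ is finite and that $K_1(D_{\sg}(X))=0$.

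Two classical conjectures point towards a positive answer. Geller \cite{Geller} conjectured that a one-dimensional local domain is regular if its $K_2$ injects into that of its fraction field. Vorst \cite{Vorst} conjectured that a $d$-dimensional affine variety is regular if it is $K_{d+1}$-regular; here $X$ is \emph{$K_m$-regular} if $K_m(X)\simeq K_m(X\times\bA^r)$ for all $r$. Vorst's conjecture was proved by Corti\~nas--Haesemeyer--Weibel \cite{CHW} in characteristic zero, and by Kerz--Strunk--Tamme \cite{KST} over perfect fields of characteristic $p$, following work of Geisser--Hesselholt \cite{GHVorst}. Since $G$-theory is homotopy invariant, an affine variety over a perfect field is therefore smooth if \emph{all} of the products $X\times\bA^r$ satisfy Poincar\'e duality. Our first result shows that the products are not needed.

\begin{theorem}\label{thm:affine}
Let $X$ be a variety over a perfect field. If some connected component of $\Sing(X)$ has a quasi-affine open neighborhood, then $X$ does not satisfy Poincar\'e duality. In particular, if $X$ is quasi-affine or has isolated singularities, then
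\[
X\text{ satisfies Poincar\'e duality}\quad\Longleftrightarrow\quad X\text{ is smooth}.
\]
\end{theorem}

Thus, over a perfect field, Question~\ref{q:main} has a positive answer in dimension at most two. Our main result is that the answer is negative in higher dimensions. Call a non-zero dg category a \emph{phantom} if every additive invariant vanishes on it, see \S\ref{ss:additive}.

\begin{theorem}\label{thm:main}
Let $k$ be any field and let $d\geq3$; if $k=\FF_2$, assume $d\geq4$. Then there is a singular, geometrically normal, projective variety $X$ of dimension $d$ over $k$ with the following property. For every smooth quasi-projective variety $S$, the category $D_{\sg}(X\times S)$ is a phantom, and so
\[
K_n(X\times S)\xrightarrow{\ \simeq\ }G_n(X\times S)\qquad\text{for all }n\in\ZZ.
\]
If $6$ is invertible in $k$, we may take $X$ to have transversal $A_2$-singularities along a curve.
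\end{theorem}

Over $\CC$, a threefold with this property is easy to write down. Let $\{q=0\}$ and $\{c=0\}$ be a smooth conic and a smooth cubic in $\bP^2$ which are tangent at some point, and consider the singular K3 surface
\[
F=\{x^2=q(z_0,z_1,z_2),\ \ y^3=c(z_0,z_1,z_2)\}\subset\bP^4.
\]
The group $\mu_2\times\mu_3$ acts on $F$ by scaling $x$ and $y$. Letting it act freely by translations on an elliptic curve $E$, we may take $X=(E\times F)/(\mu_2\times\mu_3)$; see Example~\ref{ex:K3}.

The closest earlier work concerns singular schemes which are $K_m$-regular for all $m$. A non-reduced example was found by Corti\~nas--Haesemeyer--Weibel \cite[Theorem~5.2]{CHW}, a non-normal one by Haesemeyer--Weibel \cite[Theorem~4.3]{HW}, and normal ones by Satriano--Shen \cite[Theorem~1.2]{SS}. The idea of twisting a singularity over an elliptic curve comes from these papers. They do not discuss the Cartan maps, although one can deduce from the computation in \cite{HW} that the non-normal surface considered there, a bundle of cusps, satisfies Poincar\'e duality. All three results are in characteristic zero and assume a non-torsion line bundle of degree zero, which does not exist over $\overline{\FF}_p$. Taking $S=\bA^r$ in Theorem~\ref{thm:main} removes both restrictions.

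\begin{corollary}\label{cor:regular}
Over every field, and in particular over every finite field, there is a singular normal projective variety which is $K_m$-regular for all $m$.
\end{corollary}

The proof of Theorem~\ref{thm:main} makes no use of cyclic homology. If $X$ is a suitable Galois cover of degree $n$ of a regular variety, then up to line bundles, the sum of the deck transformations acts as zero on the $K$-theory of $D_{\sg}(X)$. If the deck transformations belong to an elliptic curve acting on $X$, then by Abel's theorem each of them acts unipotently. Together these facts show that a power of $n$ acts as zero. It remains to find a singular variety which is both a double cover and a triple cover of this kind.

This method produces hypersurface singularities. Our last result shows that Poincar\'e duality does not even force a normal variety to be a local complete intersection.

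\begin{theorem}\label{thm:nonlci}
There is a complex projective fourfold with finite quotient singularities which satisfies Poincar\'e duality and is not a local complete intersection. It is singular along an elliptic curve, with transversal type $\frac17(1,2,4)$.
\end{theorem}

\section{Background}

A variety is an integral separated scheme of finite type over a field $k$, and $\Sing(X)$ is the locus where $X$ is not regular. We use non-connective $K$-theory, and we regard $\Perf(X)$, $D^b(X):=D^b(\Coh X)$, and $D_{\sg}(X)$ as dg categories over $k$.

\subsection{The Cartan map and the singularity category}
The category $D_{\sg}(X)$ is zero if and only if $X$ is regular, see \cite{Orlov}. Put $K^{\sg}(X):=K(D_{\sg}(X))$. By \cite{Schlichting}, there is a cofiber sequence of spectra
\[
K(X)\longrightarrow G(X)\longrightarrow K^{\sg}(X),
\]
so $X$ satisfies Poincar\'e duality if and only if $K^{\sg}(X)\simeq0$.

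Let $KH(X)$ be homotopy $K$-theory \cite{WeibelKH}, the realization of the simplicial spectrum $K(X\times\Delta^\bullet)$. If $X$ is $K_m$-regular for all $m$, then $K(X)\simeq KH(X)$. The structure maps of $X\times\Delta^\bullet$ have finite Tor-dimension, so we may also form $G(X\times\Delta^\bullet)$, which is constant by homotopy invariance of $G$-theory. Hence the Cartan map factors as
\begin{equation}\label{eq:factor}
K(X)\longrightarrow KH(X)\longrightarrow G(X).
\end{equation}

\begin{lemma}\label{l:excision}
Let $\Phi$ be the cofiber of either $K\to G$ or $K\to KH$. Let $Z$ be a union of connected components of $\Sing(X)$, and let $U\subset X$ be open with $U\cap\Sing(X)=Z$. Then $\Phi(X)\simeq\Phi(U)\oplus\Phi(X\setminus Z)$. In particular, $\Phi(X)\simeq\Phi(U)$ if $Z=\Sing(X)$.
\end{lemma}

\begin{proof}
Each of $K$, $KH$, and $G$ satisfies the Mayer--Vietoris property for open covers \cite{TT,WeibelKH,Quillen}, so $\Phi$ does too. Moreover, $\Phi$ vanishes on regular schemes, and in particular on $U\setminus Z$.
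\end{proof}

\subsection{Additive invariants}\label{ss:additive}
For a dg category $\cC$, let $\cR(\cC)$ be the Grothendieck group of the triangulated category of endofunctors of $\cC$, taken in the sense of Morita theory. Composition makes $\cR(\cC)$ a ring. An \emph{additive invariant} is a Morita invariant functor $\Phi$ from dg categories to an additive category which takes semiorthogonal decompositions to direct sums. Examples are the functors $K_n$ and $HH_n$. By \cite{Tabuada}, every additive invariant induces a ring homomorphism $\cR(\cC)\to\End(\Phi(\cC))$. Thus, a non-zero category with $\cR(\cC)=0$ is a phantom. We do not require a phantom to be smooth or proper.

If $\cC$ is one of $\Perf(X)$, $D^b(X)$, or $D_{\sg}(X)$, then tensor product gives a ring homomorphism $K_0(X)\to\cR(\cC)$. We will use the standard fact that if $X$ is quasi-projective, then
\begin{equation}\label{eq:nilpotent}
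[L]-1\in K_0(X)\text{ is nilpotent for every line bundle }L.
\end{equation}
Indeed, if $L$ is generated by $r$ global sections, the Koszul complex gives $(1-[L]^{-1})^r=0$, and every line bundle is a ratio of two globally generated ones.

\subsection{Trace methods}
The results of this subsection are used only in \S\ref{s:affine}.

For schemes over $\QQ$, let $HN$ denote negative cyclic homology relative to $\QQ$. It has a functorial Hodge decomposition $HN\simeq\prod_i HN^{(i)}$, and for $Y$ smooth over $\QQ$,
\begin{equation}\label{eq:hodge}
HN^{(i)}(Y)\simeq R\Gamma(Y,\Omega^{\geq i}_{Y/\QQ})[2i];
\end{equation}
see \cite[Chapters~4 and~5]{LodayBook} and \cite{WeibelHodge}. For any commutative $\QQ$-algebra $R$, there is a natural map $HN_n^{(n)}(R)\to HH_n^{(n)}(R)=\Omega^n_{R/\QQ}$. When $R$ is smooth, it is the inclusion of the closed forms. Let $HN_{\cdh}$ be the cdh sheafification of $HN$. By \cite{CHSW} and \cite{Haesemeyer} (see \cite[Theorem~1.6]{CHW}), for $Y$ of finite type over $\QQ$, the Chern character gives a homotopy cartesian square
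\begin{equation}\label{eq:square}
\begin{CD}
K(Y) @>>> HN(Y)\\
@VVV @VVV\\
KH(Y) @>>> HN_{\cdh}(Y).
\end{CD}
\end{equation}

For a commutative $\FF_p$-algebra $R$, we use the Dennis trace $\tr\colon K_n(R)\to HH_n(R/\FF_p)$. If $R$ is smooth over $\FF_p$, the Hochschild--Kostant--Rosenberg isomorphism
\begin{equation}\label{eq:HKR}
g\,dy_1\wedge\dots\wedge dy_n\longmapsto\sum_{\tau\in S_n}\sgn(\tau)\,g\otimes y_{\tau(1)}\otimes\dots\otimes y_{\tau(n)}
\end{equation}
identifies $\Omega^n_{R/\FF_p}$ with $HH_n(R/\FF_p)$. The trace is multiplicative, and it sends a symbol $\{u_1,\dots,u_n\}$ to $\pm\, d\log u_1\wedge\dots\wedge d\log u_n$, see \cite{GHTC}. Lastly, Geisser and Levine \cite{GL} proved that $K_n(L;\ZZ/p)$ embeds in $\Omega^n_{L/\FF_p}$ for every field $L$ of characteristic $p$.

\section{Singularities with quasi-affine neighborhoods: proof of Theorem~\ref{thm:affine}}\label{s:affine}

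Near a singular point there is a non-zero differential form whose degree exceeds the dimension. We lift such a form to $K$-theory and show that $G$-theory cannot account for the resulting class. Forms of this kind are also what drives the proofs of Vorst's conjecture in \cite{CHW,GHVorst,KST}. Since Poincar\'e duality need not pass to open subsets, we must construct the class on a neighborhood of a whole component of $\Sing(X)$. We do this by pulling it back from a universal example.

\subsection{The universal class in characteristic zero}

\begin{lemma}\label{l:char0}
Let $R=\QQ[y_1,\dots,y_n]/(h)$ with $h\neq0$. Then there is a class $\xi\in K_n(R)$ which vanishes in $KH_n(R)$ and whose image under
\[
K_n(R)\longrightarrow HN_n^{(n)}(R)\longrightarrow\Omega^n_{R/\QQ}
\]
is $dy_1\wedge\dots\wedge dy_n$.
\end{lemma}

\begin{proof}
We first show that $HN^{(n)}_{\cdh}(Y)\simeq0$ for every finite type $\QQ$-scheme $Y$ with $\dim Y<n$. If $Y$ is smooth, then $K(Y)\simeq KH(Y)$, so \eqref{eq:square} gives $HN(Y)\simeq HN_{\cdh}(Y)$. The same then holds for the retract $HN^{(n)}$, which vanishes on $Y$ by \eqref{eq:hodge}. The general case follows by induction on the dimension, using resolution of singularities and cdh descent.

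The closed form $dy_1\wedge\dots\wedge dy_n$ is an element of $HN_n^{(n)}(\QQ[y_1,\dots,y_n])$. Let $\beta$ be its image in $HN^{(n)}_n(R)\subset HN_n(R)$. Since $\dim R<n$, the class $\beta$ vanishes in $\pi_nHN_{\cdh}(R)$. By \eqref{eq:square}, the pair $(0,\beta)\in KH_n(R)\oplus HN_n(R)$ therefore lifts to a class $\xi\in K_n(R)$.
\end{proof}

\subsection{The universal class in positive characteristic}

The class in the next lemma is a version of Loday's higher Dennis--Stein symbol \cite{LodaySymbols}. We include a construction.

\begin{lemma}\label{l:charp}
Let $n\geq2$, let $u=1-y_1\cdots y_n$, and let $R=\FF_p[y_1,\dots,y_n,u^{-1}]$. Then there is a class $\xi\in K_n(R)$ with
\[
\tr(\xi)=\pm\, u^{-1}\,dy_1\wedge\dots\wedge dy_n.
\]
\end{lemma}

\begin{proof}
Let $D=\{u=0\}\subset\bA^n$, and consider the localization sequence
\[
K_n(R)\xrightarrow{\ \partial\ }K_{n-1}(D)\longrightarrow K_{n-1}(\bA^n)\longrightarrow K_{n-1}(R).
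\]
The last map is injective, since $K_{n-1}(\bA^n)=K_{n-1}(\FF_p)$ and $\Spec R$ has a rational point. So $\partial$ is surjective.

The divisor $D$ is closed in $V:=\{y_2\cdots y_n\neq0\}=\bA^1\times\bG_m^{n-1}$. Let $s=\{u,y_2,\dots,y_n\}\in K_n(V\setminus D)$, and choose $\xi\in K_n(R)$ with $\partial\xi=\partial s$. By the localization sequence for $D\subset V$, the class $\xi|_{V\setminus D}-s$ comes from $K_n(V)=K_n(\bG_m^{n-1})$. Its trace is thus pulled back from $\Omega^n_{\bG_m^{n-1}}=0$. Hence, on $V\setminus D$ we have
\[
\tr(\xi)=\tr(s)=\pm\,\frac{du}{u}\wedge\frac{dy_2}{y_2}\wedge\dots\wedge\frac{dy_n}{y_n}=\mp\,u^{-1}\,dy_1\wedge\dots\wedge dy_n.
\]
Since $\Omega^n_{R/\FF_p}$ is torsion-free, this equality holds on all of $\Spec R$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:affine}}

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
Let $d=\dim X$, and let $U$ be a quasi-affine neighborhood of a connected component $Z$ of $\Sing(X)$. After removing the other components, we may assume $U\cap\Sing(X)=Z$. By Lemma~\ref{l:excision}, it is enough to show that Poincar\'e duality fails for $U$, and we are free to shrink $U$ around $Z$.

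Give $Z$ its reduced structure, let $x$ be a closed point at which $Z$ is regular, and let $\fm$ and $\kappa$ be the maximal ideal and the residue field of $\cO_{X,x}$. Since $\dim_\kappa\fm/\fm^2>d>\dim Z$, the ideal of $Z$ is not contained in $\fm^2$. Coherent sheaves on $U$ are globally generated, so there are functions $f_1,\dots,f_{d+1}\in\cO(U)$ which vanish at $x$, are linearly independent in $\fm/\fm^2$, and satisfy $f_1|_Z=0$.

\medskip
\noindent\textbf{Characteristic zero.}
The functions $f_1,\dots,f_{d+1}$ are algebraically dependent over $k$, and hence over a finitely generated subfield $k_0\subset k$. Let $f_{d+2},\dots,f_n$ be a transcendence basis of $k_0$ over $\QQ$. Then $f_1,\dots,f_n$ are algebraically dependent over $\QQ$, so $y_i\mapsto f_i$ defines a morphism $f\colon U\to\Spec R$ with $R$ as in Lemma~\ref{l:char0}. The class $f^*\xi\in K_n(U)$ vanishes in $KH_n(U)$, and hence in $G_n(U)$ by \eqref{eq:factor}. On the other hand, the exact sequence
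\[
0\longrightarrow\fm/\fm^2\longrightarrow\Omega^1_{\cO_{X,x}/\QQ}\otimes\kappa\longrightarrow\Omega^1_{\kappa/\QQ}\longrightarrow0
\]
shows that $df_1,\dots,df_n$ are linearly independent in its middle term. So the image $df_1\wedge\dots\wedge df_n$ of $f^*\xi$ in $\Omega^n_{\cO_{X,x}/\QQ}$ is non-zero. Thus, $K_n(U)\to G_n(U)$ is not injective.

\medskip
\noindent\textbf{Characteristic $p$.}
Let $n=d+1$. Since $f_1$ vanishes on $Z$, we may shrink $U$ so that $1-f_1\cdots f_n$ is a unit. We obtain a morphism $f\colon U\to\Spec R$ with $R$ as in Lemma~\ref{l:charp}. Since $k$ is perfect, the ring $B=\cO_{X,x}/\fm^2$ is the trivial square-zero extension of $\kappa$ by $\fm/\fm^2$. Its normalized Hochschild complex over $\kappa$, with coefficients in $\kappa$, has zero differential. We therefore have a homomorphism
\[
K_n(U)\longrightarrow K_n(B)\xrightarrow{\ \tr\ }HH_n(B/\FF_p)\longrightarrow HH_n(B/\kappa;\kappa)=(\fm/\fm^2)^{\otimes n}.
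\]
By Lemma~\ref{l:charp} and \eqref{eq:HKR}, it sends $f^*\xi$ to $\pm\sum_\tau\sgn(\tau)f_{\tau(1)}\otimes\dots\otimes f_{\tau(n)}\neq0$. The target is killed by $p$, so $K_n(U)/p\neq0$.

Every residue field $L$ of $U$ is finitely generated of transcendence degree at most $d$ over the perfect field $k$. Hence $\Omega^n_{L/\FF_p}=0$, and so $K_n(L;\ZZ/p)=0$ by \cite{GL}. Quillen's coniveau spectral sequence \cite[\S7]{Quillen} now gives $G_n(U;\ZZ/p)=0$, and therefore $G_n(U)/p=0$. Thus, $K_n(U)$ and $G_n(U)$ are not isomorphic.
\end{proof}

\section{Covers of coprime degrees: proof of Theorem~\ref{thm:main}}

We say that a finite flat morphism $\pi\colon X\to W$ is \emph{monogenic} if, \'etale locally on $W$, the $\cO_W$-algebra $\pi_*\cO_X$ is generated by one element. It then has the local form $\cO_W[T]/(P)$ with $P$ monic. This property is stable under base change. We deduce Theorem~\ref{thm:main} from the following general criterion.

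\begin{theorem}\label{thm:criterion}
Let $E$ be an elliptic curve acting on a quasi-projective variety $X$, and let $H\subset E(k)$ be a subgroup of order $n$ which acts faithfully. Suppose there is an $H$-invariant monogenic morphism $\pi\colon X\to W$ of degree $n$, where $W$ is a regular variety. Then $n$ is nilpotent in the ring $\cR(D_{\sg}(X))$.
\end{theorem}

We will apply this to a single variety with both $n=2$ and $n=3$. The device of playing coprime torsion orders against each other to obtain a phantom was used, for tensor products of quasi-phantoms, by Gorchinskiy and Orlov \cite{GO}.

\subsection{Proof of Theorem~\ref{thm:criterion}}

Our first lemma is the one-dimensional case of Bloch's nilpotence theorem for the Pontryagin product \cite{Bloch}, transferred to endofunctors.

\begin{lemma}[Translations]\label{l:translations}
Let an elliptic curve $E$ act on a variety $X$, and let $\cC$ be $\Perf(X)$, $D^b(X)$, or $D_{\sg}(X)$. For $a\in E(k)$, let $t_a\in\cR(\cC)$ be the class of $a^*$. Then $a\mapsto t_a-1$ is a homomorphism from $E(k)$ to the additive group of $\cR(\cC)$. In particular, $(t_a-1)^2=0$, and if $na=0$, then $nt_a=n$.
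\end{lemma}

\begin{proof}
Let $\mu\colon E\times X\to X$ be the action. For $\cF\in\Perf(E)$, consider the functor
\[
\Psi_\cF(M)=R\pr_{2*}(\pr_1^*\cF\otimes^L\mu^*M).
\]
Since $\mu$ is flat, $\pr_1^*\cF$ is perfect, and $\pr_2$ is smooth and proper, $\Psi_\cF$ preserves both $\Perf(X)$ and $D^b(X)$. So it acts on $\cC$. The construction is exact in $\cF$, and hence defines an additive map $K_0(E)\to\cR(\cC)$, which sends $[\cO_a]$ to $t_a$. In $K_0(E)=\ZZ\oplus\Pic(E)$, Abel's theorem gives
\[
[\cO_{a+b}]+[\cO_0]=[\cO_a]+[\cO_b].
\]
This proves the first claim. The others follow, since $t_a^2=t_{2a}$.
\end{proof}

For branched covers of the form $z^n=f$, the next lemma is closely related to results on syzygies due to Kn\"orrer \cite{Knorrer} and Herzog--Popescu \cite{HP}.

\begin{lemma}[Deck transformations]\label{l:deck}
Let $\pi\colon X\to W$ be a monogenic morphism of varieties of degree $n$, and let $H=\{h_1,\dots,h_n\}$ be a group of order $n$ acting faithfully on $X$ over $W$. Then there are line bundles $L_1,\dots,L_n$ on $X$ such that the functor $\pi^*\pi_*$ on $\Coh(X)$ has a filtration whose graded pieces are the functors $M\mapsto L_i\otimes h_i^*M$.
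\end{lemma}

\begin{proof}
Let $\Gamma_j=\{(x,h_jx)\}\subset X\times_WX$ be the graph of $h_j$, and for $0\leq i\leq n$ let
\[
\cI_i=\ker\Big(\cO_{X\times_WX}\longrightarrow\bigoplus_{j\leq i}\cO_{\Gamma_j}\Big).
\]
We claim that $\cI_n=0$ and that $\cI_{i-1}/\cI_i$ is a line bundle on $\Gamma_i\simeq X$.

The claim may be checked after an \'etale base change on $W$. We may thus replace $W$ by $\Spec A$ and $X$ by $\Spec B$, where $B=A[x]\simeq A[T]/(P)$ is reduced and $P$ is monic of degree $n$. Then $B\otimes_AB=B[T]/(P)$, and $\Gamma_j$ is defined by $T=x_j$, where $x_j=h_j^*x$. The group $H$ acts faithfully on $k(X)$ and $[k(X):k(W)]=|H|$, so $\pi$ is generically an $H$-torsor. Hence $x_1,\dots,x_n$ have distinct images in the residue field of each minimal prime of $B$.

Let $P_i=\prod_{j\leq i}(T-x_j)$, and suppose $Q\in B[T]$ vanishes at $x_1,\dots,x_i$. The remainder of $Q$ on division by $P_i$ has degree less than $i$, and it has $i$ distinct roots in the residue field of each minimal prime. As $B$ is reduced, this remainder is zero. Therefore $\cI_i$ is generated by $P_i$, and $P=P_n$. Since $P_{i-1}$ is monic, we have $(P_{i-1})/(P_i)\simeq B[T]/(T-x_i)$, which proves the claim.

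Let $L_i=\cI_{i-1}/\cI_i$. These sheaves are flat over $X$ via the second projection $p_2$, so the filtration $\cI_\bullet$ induces a functorial filtration on $p_2^*M$ with graded pieces $L_i\otimes p_2^*M$. Now apply the exact functor $p_{1*}$ and use $p_{1*}p_2^*=\pi^*\pi_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Since $W$ is regular, $\pi^*\pi_*$ takes $D^b(X)$ into $\Perf(X)$, and so it induces the zero functor on $D_{\sg}(X)$. The graded pieces in Lemma~\ref{l:deck} are exact functors which preserve $\Perf(X)$, and hence the same is true of the steps of the filtration. We obtain the relation
\[
\sum_{i=1}^n[L_i]\,t_{h_i}=0\qquad\text{in }\cR(D_{\sg}(X)).
\]
Multiply this by $n$. Lemma~\ref{l:translations} gives $nt_{h_i}=n$, so
\[
n(n+\nu)=0,\qquad\text{where }\nu=\sum_{i=1}^n([L_i]-1).
\]
By \eqref{eq:nilpotent}, we have $\nu^r=0$ for some $r$. Therefore $n^{r+1}=n(-\nu)^r=0$.
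\end{proof}

One cover is already enough for $K$-regularity.

\begin{corollary}\label{cor:onecover}
In the situation of Theorem~\ref{thm:criterion}, suppose that $n$ is invertible in $k$. Then $X$ is $K_m$-regular for all $m$.
\end{corollary}

\begin{proof}
Write $K(X\times\bA^r)\simeq K(X)\oplus N$. Since $G$-theory is homotopy invariant, $N[1]$ is a direct summand of $K^{\sg}(X\times\bA^r)$. By Theorem~\ref{thm:criterion} applied to $X\times\bA^r$, the homotopy groups of $N$ are killed by a power of $n$. But $K$-theory with $\ZZ/n$-coefficients is homotopy invariant on $\ZZ[1/n]$-schemes \cite[Theorem~9.5]{TT}, so $n$ is invertible on these groups. Hence $N\simeq0$.
\end{proof}

\subsection{Twisting by a subgroup of order six}

For the rest of this section, let $H=H_2\times H_3$, where $H_n=\ZZ/n$.

\begin{proposition}\label{prop:twist}
Let $F$ be a geometrically integral projective variety with a faithful action of $H$. For $n=2,3$, suppose there is an $H$-equivariant monogenic morphism $F\to W_n$ of degree $n$, where $W_n$ is a smooth projective variety on which $H_n$ acts trivially. Let $A$ be an abelian variety with an embedding $H\subset A(k)$ such that each $H_n$ lies in an elliptic curve $E_n\subset A$. Let
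\[
X=(A\times F)/H,\qquad\text{where }h\cdot(a,f)=(a-h,hf).
\]
Then $\cR(D_{\sg}(X\times S))=0$ for every smooth quasi-projective variety $S$.
\end{proposition}

\begin{proof}
The action of $H$ on $A\times F$ is free, and $X$ is a geometrically integral projective variety. In particular, $X\times S$ is a quasi-projective variety. The group $A$ acts on $X$ by translation in the first coordinate, and for $h\in H$ we have $[a+h,f]=[a,hf]$. Thus, the subgroup $H_n\subset E_n(k)$ acts on the fibers of $X\to A/H$ through its action on $F$. In particular, it acts faithfully.

Let $X_n=(A\times W_n)/H$, which is a smooth variety. The morphism $X\to X_n$ is $H_n$-invariant because $H_n$ acts trivially on $W_n$. Its base change along the \'etale cover $A\times W_n\to X_n$ is $A\times F\to A\times W_n$, so it is monogenic of degree $n$. Applying Theorem~\ref{thm:criterion} to $X\times S\to X_n\times S$, we see that both $2$ and $3$ are nilpotent in $\cR(D_{\sg}(X\times S))$. Hence this ring is zero.
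\end{proof}

\begin{example}\label{ex:K3}
Let $k=\CC$, and let $F=\{x^2=q,\ y^3=c\}\subset\bP^4$ be as in the introduction. Forgetting $x$ exhibits $F$ as a double cover of the smooth cubic surface $W_2=\{y^3=c\}$. Forgetting $y$ exhibits it as a cyclic triple cover of the smooth quadric $W_3=\{x^2=q\}$. Both covers are visibly monogenic. By the Jacobian criterion, the singular points of $F$ are those with $x=y=0$ which lie over a point of tangency of the conic and the cubic. So $F$ is a complete intersection surface with isolated singularities, and hence is normal and connected. Proposition~\ref{prop:twist} applies with $A$ any elliptic curve.
\end{example}

\subsection{Examples over an arbitrary field}

In order to avoid roots of unity and restrictions on the characteristic, we build $F$ from covers of curves. Fix an elliptic curve $E_0$ over the prime field $k_0\subset k$. By a \emph{$\ZZ/n$-cover} we mean a morphism $C\to E_0$ of degree $n$, where $C$ is a smooth projective geometrically connected curve with a faithful action of $\ZZ/n$ over $E_0$. Such a cover is monogenic. Indeed, its geometric fibers are products of truncated polynomial rings, so each closed fiber is generated by one element after a finite extension of the perfect field $k_0$, and Nakayama's lemma applies.

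\begin{lemma}\label{l:covers}
There is a ramified $\ZZ/3$-cover of $E_0$. For every closed point $Q\in E_0$, there is a $\ZZ/2$-cover of $E_0$ which is ramified over $Q$.
\end{lemma}

\begin{proof}
The automorphisms $x\mapsto1-x$ and $x\mapsto1/(1-x)$ of $\bP^1$ have orders $2$ and $3$ in every characteristic. For $n=2,3$, let $\theta_n\colon\bP^1\to\bP^1$ be the corresponding quotient map, and let $b_n$ be the closed point of the target lying below a geometric fixed point. Since $x\mapsto1-x$ fixes $\infty$, we may take $b_2$ to be rational.

Let $Q\in E_0$ be a closed point whose residue field $\kappa(Q)$ contains $\kappa(b_n)$. For $n=2$ this is no condition. For $n=3$, we may take a point above $b_3$ for any finite map $E_0\to\bP^1$. Choose a coordinate on the target which is finite at $b_n$, with value $\beta\in\kappa(Q)$. Since $k_0$ is perfect, we have $\cO_{E_0,Q}/\fm_Q^2\simeq\kappa(Q)[\epsilon]/(\epsilon^2)$. Any rational function lifting $\beta+\epsilon$ defines a morphism $g\colon E_0\to\bP^1$ which sends $Q$ to $b_n$ and is \'etale at $Q$.

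The pullback of $\theta_n$ along $g$ is flat and generically \'etale over $E_0$, and hence is a reduced curve. Let $C$ be its normalization, which is smooth and carries a faithful action of $\ZZ/n$. Above a geometric point over $Q$, the pullback is already smooth and has just one point. Therefore $C$ is geometrically connected and $C\to E_0$ is ramified over $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin by choosing $A$. If $k\neq\FF_2$, there is $c\in k$ with $c(c+1)(9c+1)\neq0$; for $k=\FF_3$, take $c=1$. The Weierstrass equation
\[
y^2+(1-c)xy-(c+c^2)y=x^3-(c+c^2)x^2
\]
has discriminant $c^6(c+1)^3(9c+1)$, see \cite[Table~3]{Kubert}, so it defines an elliptic curve $A$. The point $P=(0,0)$ has order $6$ in every characteristic, since $2P=(c+c^2,c^2+c^3)$ and $3P=-3P=(c,c^2)$. If $k=\FF_2$, let $A$ be the product of the curves $y^2+xy=x^3+1$ and $y^2+y=x^3$, on which the points $(0,1)$ and $(0,0)$ have orders $2$ and $3$, respectively. In either case, $A$ is as in Proposition~\ref{prop:twist}, and $m:=d-\dim A\geq2$.

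Next, we construct $F$. By Lemma~\ref{l:covers}, there is a $\ZZ/3$-cover $\psi\colon C_3\to E_0$ ramified over some point $Q$. There are also $\ZZ/2$-covers $\varphi\colon C_2\to E_0$ and $\chi\colon C\to E_0$ ramified over $Q$ and over the origin, respectively. Extend scalars to $k$, and let $F$ be the fiber over $0$ of the morphism
\[
\Sigma\colon C_3\times C_2\times C^{m-1}\longrightarrow E_0,\qquad(y,x,z_1,\dots,z_{m-1})\longmapsto\psi(y)-\varphi(x)-\sum_i\chi(z_i).
\]
The differential of $\Sigma$ vanishes exactly where every coordinate is a ramification point. There are finitely many such geometric points, and by our choice of covers, at least one of them lies on $F$. So $F$ is a divisor in a smooth variety, has dimension $m\geq2$, and has a non-empty finite set of non-smooth points. By Serre's criterion, it is geometrically normal. Since $F$ is defined over the perfect field $k_0$ and is not smooth, it is not regular.

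Let $H_2$ act on $C_2$ and let $H_3$ act on $C_3$. The projections
\[
F\longrightarrow W_2:=C_3\times C^{m-1}\qquad\text{and}\qquad F\longrightarrow W_3:=C_2\times C^{m-1}
\]
are base changes of $\varphi$ and $\psi$ along surjective morphisms. They are therefore monogenic of degrees $2$ and $3$, and they are generically torsors under $H_2$ and $H_3$. In particular, $H$ acts faithfully on $F$. The finite flat morphism $F\to W_2$ has a geometric fiber consisting of one point, so $F$ is geometrically connected, and hence geometrically integral.

Thus, Proposition~\ref{prop:twist} applies to $X=(A\times F)/H$. Since $A\times F\to X$ is an \'etale cover, $X$ is singular and geometrically normal of dimension $d$. So $D_{\sg}(X\times S)$ is non-zero, and it is a phantom.

Finally, suppose $6$ is invertible in $k$. Then $A$ is a curve and all three covers are tame. At a geometric singular point of $F$, the map $\psi$ has the form $y\mapsto y^3$ in formal coordinates, while $\varphi(x)+\sum_i\chi(z_i)$ has a non-degenerate critical point. By the Morse lemma, the formal equation of $F$ is $y^3=x^2+\sum_iz_i^2$, which is of type $A_2$.
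\end{proof}

\section{Poincar\'e duality and quotient singularities: proof of Theorem~\ref{thm:nonlci}}

In this section $k=\CC$. Let
\[
\Gamma=\langle g,\sigma\mid g^7=\sigma^3=1,\ \sigma g\sigma^{-1}=g^2\rangle,
\]
let $N=\langle g\rangle$, and let $\zeta$ be a primitive seventh root of unity. Let $V$ be the irreducible representation of $\Gamma$ for which $g$ has eigenvalues $\zeta,\zeta^2,\zeta^4$ on $V^\vee$. The quotient $V/N$ has an isolated singularity of type $\frac17(1,2,4)$ at the origin. The group $T=\bG_m\times\Gamma/N$ acts on $V/N$ and on its compactification $\bP(V\oplus\CC)/N$. Applying functorial resolution \cite[Chapter~3]{Kollar} away from the origin, we obtain a normal projective $T$-variety $Y\supset V/N$ whose only singular point is the origin.

Let $E$ be an elliptic curve with a point $a$ of order $3$. Let $\Gamma$ act on $E$ through $\Gamma/N$, with $\sigma$ acting as translation by $a$, and put $B=E/\langle a\rangle$. Choose a non-torsion line bundle $\cL\in\Pic^0(B)$. The $\bG_m$-torsor associated to $\cL$ and the $\Gamma/N$-torsor $E\to B$ together define a $T$-torsor $P\to B$. Let
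\[
X=P\times^TY\qquad\text{and}\qquad\cZ=P\times^T(V/N),
\]
and let $\rho\colon\cZ\to B$ be the projection. Since $Y$ is normal, it has a $T$-linearized ample line bundle, so $X$ is a projective fourfold. The open subset $\cZ\subset X$ contains $\Sing(X)$, which is the zero section of $\rho$. We will compare both $K(\cZ)$ and $G(\cZ)$ with $K(B)$.

\begin{proposition}\label{prop:K}
The map $\rho^*\colon K(B)\to K(\cZ)$ is an equivalence.
\end{proposition}

\begin{proof}
We use a criterion of Satriano and Shen. Let $C^p_Y=\Cone(L^p_Y\to\underline{\Omega}^p_Y)$, where $L^p_Y$ is the $p$-th derived exterior power of the cotangent complex and $\underline{\Omega}^p_Y$ is the $p$-th Du Bois complex. Let $\mathcal{D}^{p,j}$ be the vector bundle on $B$ associated to $P$ and the $T$-representation $H^j(Y,C^p_Y)$. By \cite[Theorem~5.1]{SS}, the projective variety $X$ is $K_m$-regular for all $m$ provided that $H^i(B,\Omega^q_B\otimes\mathcal{D}^{p,j})=0$ for all $i,j,p,q$.

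We check this by the weight argument of \cite[Corollary~5.3]{SS}. The complex $C^p_Y$ is supported at the origin, so we may compute on $V/N$. There, $\underline{\Omega}^p$ is the module $(\Omega^p_{\CC[V]})^N$ by \cite[Theorem~5.3]{DuBois}. In particular, $C^0_Y\simeq0$. For $p>0$, this module has strictly positive weights for $\bG_m$. The same holds for the cohomology of $L^p_{V/N}$, since $\CC[V]^N$ has a simplicial polynomial resolution on generators of positive weight. It follows that $\mathcal{D}^{p,j}$ is a direct sum of line bundles $\cL^{\otimes w}\otimes\mathcal{M}$ with $w\neq0$ and $\mathcal{M}^{\otimes3}$ trivial. These are non-trivial of degree zero, so they have no cohomology. Since $\Omega^1_B$ is trivial, the criterion applies.

Thus $K(X)\simeq KH(X)$, and so $K(\cZ)\simeq KH(\cZ)$ by Lemma~\ref{l:excision}. Scalar multiplication $\bA^1\times\cZ\to\cZ$ contracts $\cZ$ onto its zero section, and hence $\rho^*\colon K(B)\simeq KH(B)\to KH(\cZ)$ is an equivalence.
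\end{proof}

The twist by $\Gamma/N$ is what makes the next result true. The first half of its proof is a relative form of the usual computation of the $G$-theory of an isolated quotient singularity; compare \cite{PavicShinder}.

\begin{proposition}\label{prop:G}
The flat pullback $\rho^*\colon K(B)=G(B)\to G(\cZ)$ is an equivalence.
\end{proposition}

\begin{proof}
Let $\cL_E$ be the pullback of $\cL$ to $E$. Let $p\colon\cV\to E$ be the total space of the $\Gamma$-equivariant vector bundle $V\otimes\cL_E$, with zero section $i$. Then $\cZ=\cV/\Gamma$, and $\Gamma$ acts freely on $\cV\setminus E$. Taking the invariant part of the direct image is an exact functor, so by \cite{Thomason} we have a morphism of localization sequences
\[
\begin{CD}
G^\Gamma(E) @>{i_*}>> G^\Gamma(\cV) @>>> G^\Gamma(\cV\setminus E)\\
@VVV @VV{\alpha}V @VV{\simeq}V\\
G(B) @>>> G(\cZ) @>>> G(\cZ\setminus B).
\end{CD}
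\]

Since $N$ acts trivially on $E$, an equivariant coherent sheaf on $E$ decomposes as $M=\bigoplus_{j\in\ZZ/7}M_j$, where $g$ acts on $M_j$ by $\zeta^j$. The sheaf $M_0$ descends to $B$, and $\sigma$ identifies $M_{2j}$ with a translate of $M_j$ by $\pm a$. Thus $\Coh^\Gamma(E)\simeq\Coh(B)\times\cN$, where $\cN$ is the category of those $M$ with $M_0=0$. The orbits of multiplication by $2$ on the non-zero residues are $\{1,2,4\}$ and $\{6,5,3\}$, so $M\mapsto(M_1,M_6)$ is an equivalence $\cN\simeq\Coh(E)^2$.

The left vertical map in the diagram is the projection $K(B)\oplus K(\cN)\to K(B)$. We therefore have a cofiber sequence
\[
K(\cN)\xrightarrow{\ i_*\ }G^\Gamma(\cV)\xrightarrow{\ \alpha\ }G(\cZ).
\]
By equivariant homotopy invariance \cite{Thomason}, $p^*$ identifies $G^\Gamma(\cV)$ with $K(B)\oplus K(\cN)$. Under this identification, the restriction of $\alpha$ to $K(B)$ is $\rho^*$, and the Koszul resolution shows that $i_*$ is multiplication by
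\[
\lambda=\sum_{s=0}^3(-1)^s\,[\textstyle\bigwedge^sV^\vee\otimes\cL_E^{-s}].
\]
Hence $\rho^*$ is an equivalence if and only if the composite
\[
\overline{\lambda}\colon K_n(\cN)\xrightarrow{\ \lambda\ }K_n(B)\oplus K_n(\cN)\longrightarrow K_n(\cN)
\]
is bijective for every $n$.

Let $\ell$ and $t$ be the operators on $K_n(E)$ given by tensoring with $\cL_E^{-1}$ and by translating by $a$. They commute, since $\cL_E$ comes from $B$. Let $\Lambda\subset\End(K_n(E))$ be the commutative ring that they generate. By \eqref{eq:nilpotent} and Lemma~\ref{l:translations}, the ideal $J=(\ell-1,t-1)\subset\Lambda$ is nilpotent.

The weights of $g$ are $1,2,4$ on $V^\vee$, they are $3,5,6$ on $\bigwedge^2V^\vee$, and $g$ acts trivially on $\bigwedge^3V^\vee$. Given $v\in K_n(\cN)$, write $v_j\in K_n(E)$ for its image under $M\mapsto M_j$. Using $v_0=0$, we find
\begin{align*}
(\overline{\lambda}v)_1&=(1-\ell^3)v_1-\ell(v_6+v_4)+\ell^2(v_5+v_3+v_2),\\
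(\overline{\lambda}v)_6&=(1-\ell^3)v_6-\ell(v_5+v_4+v_2)+\ell^2(v_3+v_1).
\end{align*}
Here $v_2$ and $v_4$ are obtained from $v_1$ by applying powers of $t$, and likewise $v_3$ and $v_5$ are obtained from $v_6$. So $\overline{\lambda}$ acts on $K_n(\cN)=K_n(E)^2$ by a $2\times2$ matrix over $\Lambda$, whose reduction modulo $J$ is
\[
\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
The determinant of this matrix over $\Lambda$ lies in $1+J$, and hence is a unit. Thus $\overline{\lambda}$ is bijective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonlci}]
The composite of $\rho^*\colon K(B)\to K(\cZ)$ with the Cartan map of $\cZ$ is the flat pullback $G(B)\to G(\cZ)$. By Propositions~\ref{prop:K} and~\ref{prop:G}, $\cZ$ satisfies Poincar\'e duality, and so $X$ does too by Lemma~\ref{l:excision}.

Along its singular locus $B$, the variety $X$ is \'etale locally isomorphic to $\bA^1\times V/N$. The finite morphism $V\to V/N$ is \'etale away from the origin, a point of codimension $3$, and it is not \'etale at the origin. By Grothendieck's purity theorem for complete intersections \cite[Expos\'e~X, Th\'eor\`eme~3.4]{SGA2}, $V/N$ is not a local complete intersection. Hence neither is $X$.
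\end{proof}

\end{document}
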